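# Connection probabilities in the $N$-fold dimer model and canonical bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** I define a random boundary connection pattern for the superposition of $N$ dimer covers of a planar graph, for any $N\geq 2$. For $N=2$ it is the pairing studied by Kenyon and Wilson. The definition uses the canonical basis of a rectangular $\mathfrak{gl}_m$-module in place of a basis of reduced webs.

The main result is that the law of the pattern has an explicit, conformally invariant scaling limit in simply connected Temperleyan domains. I also show that each non-zero limiting probability is comparable, uniformly in the marked points, to a product of powers of their distances, with exponents read off from the crystal graph. This gives all boundary exponents of the pattern.

## 1. Introduction

In [KW] Kenyon and Wilson computed the probability that the paths of the double dimer model join marked boundary points according to a given pairing. They also showed that it has a conformally invariant scaling limit. Kenyon and Shi [KS] did the same for three dimer covers, with Kuperberg's reduced $\mathfrak{sl}_3$-webs in place of pairings.

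The superposition of $N$ dimer covers is a *multiweb* in the sense of Douglas, Kenyon and Shi [DKS], and one can ask the same question for every $N$. The results above rest on skein relations with positive coefficients which reduce any web to a basis. I know of no such relations for general $N$. So one has to say what a connection pattern is before computing its law.

Suppose there are $m$ marked points. The boundary conditions of the $N$ covers form a sequence $S=(I_1,\dots,I_N)$ of $\ell$-element subsets of $\{1,\dots,m\}$. Counting the ways to split a multiweb $W$ into covers gives a vector $[W]$ in the irreducible $\mathfrak{gl}_m$-module of highest weight $N\omega_\ell$. Its coordinates in the canonical basis $\{b_T\}$ are non-negative integers (Proposition 4.1). This allows one to draw a tableau $T$ at random from $W$, and I call $T$ the *connection pattern* (Definition 4.2).

The main result (Theorem 6.2) says that in the scaling limit
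$$
\mathbb P(T)\longrightarrow \frac{d_{S,T}\,Z_T(x_1,\dots,x_m)}{\Delta_{I_1}(x)\cdots\Delta_{I_N}(x)}. \tag{1}
$$
Here the $x_i$ are the images of the marked points under a conformal map to the upper half-plane, and $\Delta_I$ is a Vandermonde product. The integer $d_{S,T}$ is a coefficient of $b_T$. The polynomial $Z_T$ is the coordinate dual to $b_T$, evaluated at the Vandermonde matrix.

The polynomials $Z_T$ are complicated, but their size is not. In Theorem 5.2 I show that
$$
Z_T(x)\asymp\prod_{i<j}(x_j-x_i)^{c_{ij}(T)} \tag{2}
$$
uniformly on $x_1<\dots<x_m$, for explicit integers $c_{ij}(T)$. The proof uses a factorization of $Z_T$ when points merge (Proposition 5.1).

The same factorization gives the boundary exponents (Corollary 6.4). For balanced boundary conditions, a cluster of size $\varepsilon$ is attached to the other points through the $\mathfrak{sl}_N$-representation of highest weight $\lambda$ with probability either zero or of order $\varepsilon^{(\lambda,\lambda)/2}$. Finally, the $Z_T$ of a given type are always linearly independent for $N\le 3$, and this fails for each $N\geq4$ (Proposition 6.5).

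Several ingredients are known.

- The identity behind the finite formula in Proposition 4.3 is due to Fraser, Lam and Le [FLL], and to Lam [La] for $N=2,3$.
- Proposition 4.1 can be extracted from the ladders of Cautis, Kamnitzer and Morrison [CKM] and Lusztig's positivity theorem. I give a proof in which no signs occur.
- The calculation of the inverse Kasteleyn matrix follows Kenyon [Ke] and [KW].

As far as I know, the law for $N\geq 4$, its limit (1) and the estimate (2) for general $N$ are new. For $N=3$, Lafay, Le and Roussillon [LLR] studied the span of the $Z_T$, up to a common factor, as a space of $W_3$ conformal blocks.

The results concern the pattern only. I do not prove convergence of the multiweb itself, and I do not treat domains with holes.

## 2. Notation and conventions

Write $[m]=\{1,\dots,m\}$ and $\mathbb N=\{0,1,2,\dots\}$. For $I\subset[m]$ put
$$\Delta_I(x)=\prod_{i<j,\ i,j\in I}(x_j-x_i).$$
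For a partition $\mu$ with conjugate $\lambda$, put
$$n(\mu)=\sum_j (j-1)\mu_j=\sum_c\binom{\lambda_c}{2}.$$
The notation $f\asymp g$ means that $f/g$ lies between two positive constants which do not depend on the real variables.

The Chevalley generators of $\mathfrak{gl}_s$ are $E_i$ and $F_i$, where $F_i$ sends the $i$-th basis vector of $\mathbb C^s$ to the $(i+1)$-th. Their divided powers are $E_i^{(r)}$ and $F_i^{(r)}$. Canonical bases are always specialized at $q=1$. If $b$ belongs to a canonical basis, then $\langle b,\xi\rangle$ denotes the coefficient of $b$ in the vector $\xi$.

## 3. The general linear algebra and canonical bases

### 3.1. The canonical basis

Let $\mu$ be a partition with at most $s$ parts. Let $V_\mu$ be the irreducible $\mathfrak{gl}_s$-module with highest weight vector $v_\mu$, and let $B_\mu$ be its canonical basis.

A decomposition of $[s]$ into consecutive intervals $J_1,\dots,J_p$ defines a Levi subalgebra $\mathfrak l=\bigoplus\mathfrak{gl}_{J_i}$. Order the weights by the positive roots of $\mathfrak l$. For $b\in B_\mu$, let $\mu_{\mathfrak l}(b)$ be the highest weight of the connected component of $b$ in the $\mathfrak l$-crystal.

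For the following theorem see [Lu1, Theorem 22.1.7 and Chapters 14 and 27] and [Ka].

**Theorem 3.1** (Kashiwara, Lusztig).

(a) *The matrices of $E_i^{(r)}$ and $F_i^{(r)}$ in $B_\mu$ have entries in $\mathbb N$.*

(b) *The elements of $B_\mu$ in the $\mathfrak l$-submodule generated by $v_\mu$ form its canonical basis.*

(c) *For any weight $\nu$, the elements with $\mu_{\mathfrak l}(b)\geq\nu$ span an $\mathfrak l$-submodule, and so do those with $\mu_{\mathfrak l}(b)>\nu$. The quotient is a direct sum of irreducible modules, one for each component of highest weight $\nu$. Each such component maps onto the canonical basis of its summand, as a crystal.*

For an interval $J\subset[s]$, let $\mu_J(b)$ be the highest weight of the component of $b$ in the $\mathfrak{gl}_J$-crystal. It is a partition. Put
$$n_J(b)=n(\mu_J(b)),$$
which is zero if $|J|\leq 1$. If $b$ is indexed by a semistandard tableau, then $\mu_J(b)$ is the shape of the rectification of the skew tableau formed by its entries in $J$.

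### 3.2. Tensors and states

The wedge basis of $\Lambda^\ell\mathbb C^m$ consists of vectors $\mathbf e_I$, for $I\subset[m]$ with $|I|=\ell$. A *state* is a sequence $S=(I_1,\dots,I_N)$ of such subsets, and
$$\mathbf e_S=\mathbf e_{I_1}\otimes\dots\otimes\mathbf e_{I_N}.$$
I say that site $i$ holds a *particle* of color $c$ if $i\in I_c$, and a *hole* of color $c$ otherwise. The *type* of $S$ is its weight $k=(k_1,\dots,k_m)$, so $k_i$ is the number of particles at site $i$. The site is *full* if $k_i=N$ and *empty* if $k_i=0$.

The operator $F_i^{(r)}$ moves $r$ particles from site $i$ to site $i+1$ in all possible ways, each with coefficient $1$. A particle can only move into a hole of its own color. The operator $E_i^{(r)}$ does the same in the other direction.

Let $V_{m,\ell}$ be the submodule generated by $\mathbf e_{[\ell]}^{\otimes N}$. It is $V_\mu$ for $\mu=(N^\ell)$. Its canonical basis $\{b_T\}$ is indexed by the semistandard tableaux of that shape with entries in $[m]$. The *type* of $T$ is the weight of $b_T$. Write
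$$b_T=\sum_S d_{S,T}\,\mathbf e_S.$$
Then $d_{S,T}\in\mathbb N$, by positivity of the coproduct [Lu1, Theorem 14.4.13] and because the $\mathbf e_I$ form the canonical basis of $\Lambda^\ell\mathbb C^m$.

### 3.3. Total positivity

Call a real $s\times s$ matrix *flag positive* if, for every $r$, all $r\times r$ minors in its first $r$ columns are positive. The following is a case of Lusztig's theory of total positivity [Lu2].

**Lemma 3.2.** *Let $b\in B_\mu$. On flag positive matrices $g$, the function $\langle b,gv_\mu\rangle$ is a non-empty sum of Laurent monomials in these minors, with positive coefficients. In particular it is positive.*

*Proof.* Neville elimination [GP, BFZ] factors $g$ as
$$g=\exp(t_1F_{i_1})\cdots\exp(t_pF_{i_p})\,h.$$
Here $(i_1,\dots,i_p)$ is a fixed reduced word for the longest permutation and $h$ is upper triangular. The $t_a$ and the diagonal entries of $h$ are Laurent monomials in the minors above.

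The vectors $F_{i_1}^{(r_1)}\cdots F_{i_p}^{(r_p)}v_\mu$ span $V_\mu$, so $b$ occurs in one of them. All their coefficients are non-negative by Theorem 3.1(a). ∎

## 4. Multiwebs

### 4.1. The $N$-fold dimer model

Let $G$ be a finite bipartite graph embedded in a closed disc, with positive edge weights and equally many black and white vertices. Choose distinct vertices $p_1,\dots,p_m$ in cyclic order on the boundary circle, called *nodes*. Let $I_0$ be the set of indices of the white nodes, and put $\ell=|I_0|$.

For $|I|=\ell$, let $G_I$ be obtained from $G$ by deleting the nodes whose indices lie in the symmetric difference of $I$ and $I_0$. Let $D_I$ be the weighted number of dimer covers of $G_I$. Every matching which covers all vertices other than nodes is a dimer cover of exactly one $G_I$.

A *multiweb of type $k$* is a function $W$ from the edges to $\mathbb N$ whose sum around a vertex is

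- $k_i$ at a white node $p_i$,
- $N-k_i$ at a black node $p_i$,
- $N$ at any other vertex.

Its weight $\mathrm{wt}(W)$ is the product of the edge weights with these multiplicities. Let $\mathrm{col}(W,S)$ be the number of sequences of dimer covers of $G_{I_1},\dots,G_{I_N}$ whose sum is $W$, and put
$$[W]=\sum_S\mathrm{col}(W,S)\,\mathbf e_S.$$

Fix a state $S$ with all $D_{I_c}>0$. The *$N$-fold dimer model* is the sum of independent random dimer covers of the graphs $G_{I_c}$. Thus
$$
\mathbb P(W)=\frac{\mathrm{wt}(W)\,\mathrm{col}(W,S)}{D_{I_1}\cdots D_{I_N}}. \tag{3}
$$

### 4.2. Multiwebs as ladders

**Proposition 4.1.** *For any multiweb $W$ there are $m_T(W)\in\mathbb N$ such that*
$$[W]=\sum_T m_T(W)\,b_T.$$

*Proof.* Draw $G$ below a horizontal line. Join each node to that line by a *leg*, so that the legs end in the order $1,\dots,m$ from left to right. Give each leg the multiplicity which makes the sum around its node equal to $N$.

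A sequence of covers with sum $W$ is now the same as a *coloring*. This assigns to each edge or leg $e$ a set of $W(e)$ colors, such that the sets around each vertex partition $[N]$.

Inserting two bivalent vertices in an edge, with multiplicities $W(e)$, $N-W(e)$, $W(e)$, does not change the colorings. So we may assume that the height is strictly monotone along each edge and that the vertices have distinct heights.

If the lower end of an edge is black, regard its colors as particles. If the lower end is white, regard them as holes. With this rule the legs carry precisely the state $S$ of the coloring.

Let $A$ and $B$ be the particle sets at two neighboring sites. By Section 3.2, each of the following operations is a single divided power.

1. Exchange a full or an empty site with its neighbor.
2. Merge particles: $(A,B)\mapsto(A\cup B,\emptyset)$ if $A\cap B=\emptyset$, and zero otherwise.
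3. Merge holes: $(A,B)\mapsto([N],A\cap B)$ if $A\cup B=[N]$, and zero otherwise.
4. Split particles or holes into two sets of prescribed sizes, in all possible ways. These are the transposes of 2 and 3.

Now sweep a horizontal line upwards. At a generic height, form a row of sites. It starts with a reserve of full sites, continues with one site for each edge crossed by the line, and ends with a reserve of empty sites. Take the sum of the states of this row over all colorings of the part below the line. Initially this sum is the highest weight vector of $V_{M,L}$, where $L$ and $M-L$ are the initial sizes of the reserves. Choose both large.

Suppose the line passes a white vertex. The colors of its lower edges are particles and those of its upper edges are holes.

- Merge the particles of the lower edges into one site. If there are no lower edges, take an empty site from the reserve.
- The holes of this site are the colors not yet used at the vertex. Split them among the upper edges, using full sites from the reserve. If there are no upper edges, the site is full and joins the reserve.

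Operation 1 carries sites to and from the reserves. These steps enumerate the extensions of each partial coloring exactly once. At a black vertex, exchange the roles of particles and holes.

At the top we obtain $[W]$, padded on the left by $L-\ell$ full sites and on the right by empty sites. This vector is a product of divided powers applied to the highest weight vector. By Theorem 3.1(a) its canonical coordinates lie in $\mathbb N$.

Its weight differs from the highest weight by roots of the copy of $\mathfrak{gl}_m$ which acts on the legs. So it lies in the $\mathfrak{gl}_m$-submodule generated by the highest weight vector, which is the padded copy of $V_{m,\ell}$. Theorem 3.1(b) finishes the proof. ∎

### 4.3. Connection patterns

By Proposition 4.1 we have $\mathrm{col}(W,S)=\sum_T m_T(W)\,d_{S,T}$, with non-negative terms. So the following definition makes sense.

**Definition 4.2.** Given the random multiweb $W$, its *connection pattern* is the random tableau which equals $T$ with probability
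$$\frac{m_T(W)\,d_{S,T}}{\mathrm{col}(W,S)}.$$

For $N=2$, the vector $[W]$ is a power of two times the vector of the pairing defined by the paths of $W$. These vectors form the canonical basis [FK, Ma], so the pattern is that pairing.

For $N=3$, the law in [KS] is defined by the same rule, with reduced webs in place of the $b_T$. Reduced webs are themselves multiwebs, so the law of $T$ is the image of that law under a fixed Markov kernel. The two bases first differ for twelve boundary points [KK].

For general $N$, skew Howe duality identifies the $b_T$ with the dual canonical basis of $\mathfrak{sl}_N$-invariant tensors [Ma]. This identification is what permits the two comparisons above.

**Proposition 4.3.** *Let $z=\sum_I D_I\mathbf e_I$. Then $z^{\otimes N}\in V_{m,\ell}$ and*
$$\mathbb P(T)=\frac{d_{S,T}\,\langle b_T,z^{\otimes N}\rangle}{D_{I_1}\cdots D_{I_N}}.$$

*Proof.* Grouping sequences of dimer covers by their sum gives
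$$z^{\otimes N}=\sum_W\mathrm{wt}(W)[W],$$
where $W$ runs over multiwebs of all types. Hence $z^{\otimes N}\in V_{m,\ell}$ and $\langle b_T,z^{\otimes N}\rangle=\sum_W\mathrm{wt}(W)\,m_T(W)$. Now combine (3) with Definition 4.2. ∎

## 5. Partition functions

In this section $\mu$ is any partition with at most $s$ parts. Non-rectangular shapes are needed for the induction.

Let $\gamma(t)=(1,t,\dots,t^{s-1})$, and let $Y(y)$ be the matrix with rows $\gamma(y_1),\dots,\gamma(y_s)$. For $b\in B_\mu$ define
$$Z_b(y)=\langle b,\,Y(y)v_\mu\rangle .$$
This is a homogeneous polynomial of degree $n(\mu)$. A translation of $y$ multiplies $Y(y)$ on the right by an upper unitriangular matrix, which fixes $v_\mu$. So $Z_b$ is a polynomial in the *gaps* $y_{j+1}-y_j$. By Lemma 3.2 it is positive for $y_1<\dots<y_s$.

For $b=b_T\in V_{m,\ell}$ I write $Z_T$.

### 5.1. Fusion

Decompose $[s]$ into consecutive intervals $J_1,\dots,J_p$, with Levi subalgebra $\mathfrak l$. By Theorem 3.1(c), the element $b$ determines canonical basis elements
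$$b^i\in B_{\mu_{J_i}(b)},\qquad i=1,\dots,p.$$
They satisfy $\mu_J(b^i)=\mu_J(b)$ for every interval $J\subset J_i$.

Fix real numbers $z_1<\dots<z_p$, and real numbers $\eta_j$ which increase along each $J_i$.

**Proposition 5.1.** *Put $y_j=z_i+\varepsilon\eta_j$ for $j\in J_i$. Then*
$$Z_b(y)=\varepsilon^{\sum_i n_{J_i}(b)}\Big(C_b(z)\prod_{i=1}^pZ_{b^i}(\eta|_{J_i})+O(\varepsilon)\Big),$$
*where $C_b(z)>0$ does not depend on $\eta$.*

*Proof.* Apply Newton's interpolation formula to $\gamma$ on each interval. This gives
$$Y(y)=L\,H(\varepsilon)\,Y'_\varepsilon ,$$
where $L$ and $H(\varepsilon)$ are block diagonal. In a block with indices $j_1<j_2<\cdots$ we have
$$L_{j_a,j_r}=\prod_{t<r}(\eta_{j_a}-\eta_{j_t}),\qquad H(\varepsilon)=\mathrm{diag}(1,\varepsilon,\varepsilon^2,\dots),$$
and row $j_r$ of $Y'_\varepsilon$ is the divided difference $\gamma[y_{j_1},\dots,y_{j_r}]$. The matrix $L$ is lower triangular with positive diagonal. The matrix $Y'_\varepsilon$ is polynomial in $\varepsilon$, and $Y'_0$ is the confluent Vandermonde matrix of $z$.

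On a vector of weight $\nu$, the matrix $H(\varepsilon)$ acts by $\varepsilon^{h(\nu)}$, where
$$h(\nu)=\sum_i\sum_{j\in J_i}(j-\min J_i)\,\nu_j.$$
Subtracting a simple root of $\mathfrak l$ increases $h$ by one. We get
$$
Z_b(y)=\sum_{b'\in B_\mu}\langle b,Lb'\rangle\;\varepsilon^{h(\mathrm{wt}\,b')}\;\langle b',Y'_\varepsilon v_\mu\rangle. \tag{4}
$$

Put $\nu=\mu_{\mathfrak l}(b)$, so that $h(\nu)=\sum_i n_{J_i}(b)$. Let $b_0$ be the highest element in the component of $b$. If $\langle b,Lb'\rangle\neq0$, then Theorem 3.1(c) gives
$$
\mathrm{wt}\,b'\leq\mu_{\mathfrak l}(b')\leq\nu. \tag{5}
$$
So every exponent in (4) is at least $h(\nu)$. Equality forces $b'$ to be the highest element of a component of highest weight $\nu$. Since the quotient in Theorem 3.1(c) is a direct sum, it forces $b'=b_0$.

Each block of $L$ equals $Y(\eta|_{J_i})$ times an upper unitriangular matrix. Therefore
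$$\langle b,Lb_0\rangle=\prod_iZ_{b^i}(\eta|_{J_i}).$$
This proves the expansion, with $C_b(z)=\langle b_0,Y'_0v_\mu\rangle$.

It remains to show that $C_b(z)>0$. Lemma 3.2 does not apply to $Y'_0$, so consider
$$g=LH(\theta)Y_0'\qquad(\theta>0).$$
Let $I\subset[s]$ and $r_i=|I\cap J_i|$. By the Cauchy–Binet formula, the minor of $g$ with rows $I$ and the first $|I|$ columns is
$$\theta^{\sum_i\binom{r_i}{2}}\Big(\prod_i\Delta_{I\cap J_i}(\eta)\prod_{i<i'}(z_{i'}-z_i)^{r_ir_{i'}}+O(\theta)\Big).$$
So $g$ is flag positive for small $\theta$, and then $\langle b_0,gv_\mu\rangle>0$.

Since $L$ is lower triangular, $\langle b_0,Lb'\rangle\neq0$ implies $b'=b_0$ or $\mathrm{wt}\,b'>\nu$. The second case is excluded by (5), applied to $b_0$. Hence $\langle b_0,gv_\mu\rangle$ is a positive multiple of $C_b(z)$. ∎

### 5.2. A uniform estimate

For $1\le i<j\le s$ define
$$c_{ij}(b)=n_{[i,j]}(b)-n_{[i+1,j]}(b)-n_{[i,j-1]}(b)+n_{[i+1,j-1]}(b).$$
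These integers may be negative. For every interval $J$ they satisfy
$$
\sum_{i<j,\ i,j\in J}c_{ij}(b)=n_J(b). \tag{6}
$$

**Theorem 5.2.** *Uniformly for $y_1<\dots<y_s$, we have*
$$Z_b(y)\asymp\prod_{i<j}(y_j-y_i)^{c_{ij}(b)}.$$

*Proof.* Let $g=(g_1,\dots,g_{s-1})$ be the gaps. For a non-zero polynomial $P$ in $g$, let $M_P(g)$ be the maximum of the monomials $g^a$ which occur in $P$.

*Step 1: $Z_b\asymp M_{Z_b}$.* The minors in the first columns of $Y(y)$ are products of sums of gaps. By Lemma 3.2 we can therefore write $Z_bQ=P$, where $P$ and $Q$ are non-zero polynomials with non-negative coefficients. Then $P\asymp M_P$ and $Q\asymp M_Q$. Newton polytopes add under multiplication, so $M_P=M_{Z_b}M_Q$. The claim follows.

*Step 2: the monomials of $Z_b$.* For an exponent vector $a$ and an interval $J$, let $a(J)$ be the sum of the exponents of the gaps inside $J$.

Apply Proposition 5.1 to the decomposition which consists of $J$ and singletons. It shows that $Z_b$ vanishes to order $n_J(b)$ along the subspace where the gaps inside $J$ are zero. So every monomial $g^a$ of $Z_b$ satisfies
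$$
a(J)\geq n_J(b)\ \text{ for all }J,\qquad a([s])=n_{[s]}(b). \tag{7}
$$

A *binary tree* is a family of intervals obtained by splitting $[s]$ into two intervals, and repeating this until only singletons are left. I claim that, for every binary tree, some monomial of $Z_b$ gives equality in (7) for all $J$ in the tree.

Use induction on $s$, the case $s=1$ being trivial. Let $J_1,J_2$ be the first splitting. In Proposition 5.1 take $\eta=0$ at the right end of $J_1$ and at the left end of $J_2$. Then $z_2-z_1$ is the gap between them, and $\varepsilon$ scales exactly the other gaps. By homogeneity, the part of $Z_b$ of lowest degree in those other gaps is a positive multiple of
$$(z_2-z_1)^{e}\,Z_{b^1}Z_{b^2}$$
for some $e$. The three factors involve disjoint sets of gaps. So the claim for $b^1$ and $b^2$ implies the claim for $b$.

*Step 3: comparison.* Given $g$, form a binary tree by always splitting at a largest gap. For $J$ in the tree with $|J|\geq2$, let $g_J$ be the gap at which $J$ is split, and let $J^+$ be the parent of $J$. Set $g_{J^+}=1$ for $J=[s]$. For any integer vector $a$ we have
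$$g^a=\prod_J\big(g_J/g_{J^+}\big)^{a(J)}.$$
The ratios with $J\neq[s]$ are at most one. So Step 2 gives
$$
M_{Z_b}(g)=\prod_J\big(g_J/g_{J^+}\big)^{n_J(b)}. \tag{8}
$$

If $J$ is the smallest interval of the tree which contains $i$ and $j$, then
$$g_J\leq y_j-y_i\leq s\,g_J.$$
Hence $\prod(y_j-y_i)^{c_{ij}(b)}$ is comparable to a Laurent monomial $g^a$ with $a(J)=\sum_{i<j\in J}c_{ij}(b)$ for all $J$ in the tree. By (6), this monomial is the right-hand side of (8). ∎

## 6. The scaling limit

### 6.1. Temperleyan domains

Let $\Omega$ be a Jordan domain, with distinct boundary points $a_0,a_1,\dots,a_m$ in counterclockwise order. Let $\Omega_\delta$ be a union of squares of $\delta\mathbb Z^2$, bounded by a simple closed path. Assume that these paths converge uniformly to $\partial\Omega$ as parametrized curves.

Choose a boundary vertex $r$ of $\Omega_\delta$ which tends to $a_0$. The *Temperleyan graph* $G_\delta$ is defined as follows.

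- Its black vertices are the squares of $\Omega_\delta$ and the vertices of $\Omega_\delta$ other than $r$.
- Its white vertices are the edges of $\Omega_\delta$.
- Its edges are the incidences, all of weight one.

This graph is balanced by Euler's formula. It has a dimer cover by Temperley's bijection with spanning trees [Ke].

Fix $I_0\subset[m]$. Let the node $p_i$ tend to $a_i$. It is a boundary edge if $i\in I_0$ and a boundary vertex otherwise. For $j\in I_0$, assume that $\partial\Omega$ and $\partial\Omega_\delta$ are straight in a fixed disc around $a_j$.

Let $\varphi$ map $\Omega$ conformally onto the upper half-plane, with $\varphi(a_0)=\infty$. Put $x_i=\varphi(a_i)$, so that $x_1<\dots<x_m$.

**Lemma 6.1.** *There are positive numbers $\kappa,t_1,\dots,t_m$, depending on $\delta$, such that for all $I$ with $|I|=\ell$,*
$$D_I=\kappa\Big(\prod_{i\in I}t_i\Big)\big(\Delta_I(x)+o(1)\big)\qquad(\delta\to0).$$

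*Proof.* Orient the edges of $\Omega_\delta$, with the boundary running counterclockwise. Let $u$ be a function on the black vertices, extended by zero to $r$ and to the exterior. Put
$$(Ku)(e)=u(e^+)-u(e^-)-u(e^L)+u(e^R).$$
Here $e^-$ and $e^+$ are the tail and the head of $e$, and $e^L$ and $e^R$ are the faces on its left and right.

The bounded faces of $G_\delta$ are quadrilaterals, and the product of the signs of $K$ around each is $-1$. So $K$ is a Kasteleyn matrix. Its restriction to $G_I$ is one too, because the nodes lie on the outer face and no cycle encloses them. Put $A=I\setminus I_0$ and $B=I_0\setminus I$. Jacobi's formula for complementary minors gives
$$
D_I/D_{I_0}=\big|\det\big(K^{-1}(p_i,p_j)\big)_{i\in A,\,j\in B}\big|. \tag{9}
$$

Fix $j\in I_0$, let $f_j$ be the square which contains the edge $p_j$, and let $u=K^{-1}(\cdot,p_j)$. Sum the equation $Ku=1_{p_j}$ counterclockwise around each square. This shows that, on squares, $-u$ is the Dirichlet Green function of the lattice Laplacian with pole $f_j$.

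Thus, for a boundary edge $e$, the number $-u(e^L)$ is the probability that simple random walk on the squares, started at $f_j$, exits through $e$. Now sum $Ku=1_{p_j}$ along the boundary from $r$ to a black node $p_i$. We find
$$K^{-1}(p_i,p_j)=\operatorname{sgn}(i-j)\;\omega_\delta(f_j).$$
Here $\omega_\delta$ is the discrete harmonic measure of the boundary arc between $r$ and $p_i$ which does not contain $p_j$.

The functions $\omega_\delta$ converge to the corresponding harmonic measure $\omega$ in $\Omega$, see [CS, Section 3]. Near $a_j$ they vanish on the row of squares just outside the domain. By odd reflection they extend to bounded discrete harmonic functions in a fixed neighborhood of $a_j$. So their difference quotients converge there as well, and $\delta^{-1}\omega_\delta(f_j)$ tends to the inward normal derivative of $\omega$ at $a_j$. Computing this derivative in the half-plane gives
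$$\delta^{-1}K^{-1}(p_i,p_j)\longrightarrow\frac{|\varphi'(a_j)|}{\pi\,(x_i-x_j)}.$$

Put $\rho_i=\prod_{j\in I_0\setminus\{i\}}|x_i-x_j|$. Cauchy's determinant formula gives
$$\Big|\det\Big(\frac1{x_i-x_j}\Big)_{i\in A,\,j\in B}\Big|=\frac{\Delta_A(x)\Delta_B(x)}{\prod_{i\in A,\,j\in B}|x_i-x_j|}=\frac{\Delta_I(x)}{\Delta_{I_0}(x)}\cdot\frac{\prod_{j\in B}\rho_j}{\prod_{i\in A}\rho_i}.$$
The lemma follows from (9), with
$$t_i=\frac1{\rho_i}\quad(i\notin I_0),\qquad t_j=\frac{\pi}{\delta\,|\varphi'(a_j)|\,\rho_j}\quad(j\in I_0),$$
and with $\kappa$ determined by the case $I=I_0$. ∎

### 6.2. Convergence

**Theorem 6.2.** *Let $N\geq2$ and let $S=(I_1,\dots,I_N)$ be any state. As $\delta\to0$, the law of the connection pattern of the $N$-fold dimer model on $G_\delta$ converges to*
$$P_S(T;x)=\frac{d_{S,T}\,Z_T(x)}{\Delta_{I_1}(x)\cdots\Delta_{I_N}(x)}.$$
*This limit depends only on the conformal type of $(\Omega;a_1,\dots,a_m)$. It is positive if and only if $d_{S,T}\neq0$, and in that case*
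$$P_S(T;x)\asymp\prod_{i<j}(x_j-x_i)^{\,c_{ij}(b_T)-s_{ij}},\qquad s_{ij}=\#\{c: i,j\in I_c\}.$$

*Proof.* By Lemma 6.1, all $D_I$ are positive for small $\delta$. So the model is defined and Proposition 4.3 applies.

The formula in Proposition 4.3 is unchanged when each $D_I$ is multiplied by $\kappa\prod_{i\in I}t_i$. Indeed, $d_{S,T}\neq0$ forces $S$ and $T$ to have the same type $k$, so numerator and denominator are both multiplied by $\kappa^N\prod_i t_i^{k_i}$.

We may therefore replace $z$ by a vector which tends to
$$\sum_I\Delta_I(x)\,\mathbf e_I=Y(x)\,\mathbf e_{[\ell]}.$$
Its $N$-th tensor power still lies in $V_{m,\ell}$ and tends to $Y(x)\,\mathbf e_{[\ell]}^{\otimes N}$. This proves convergence.

A real Möbius transformation of determinant one which keeps the $x_i$ in increasing order multiplies $\Delta_I(x)$ by $\prod_{i\in I}|cx_i+d|^{1-\ell}$, where $(c,d)$ is the lower row of its matrix. By the same invariance, $P_S$ does not change. So it depends neither on $\varphi$ nor on the position of $a_0$ between $a_m$ and $a_1$.

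The remaining assertions follow from Lemma 3.2 and Theorem 5.2. ∎

**Example 6.3.** Let $m=4$, $\ell=2$ and $N=2p$. Let $S$ consist of $p$ copies of $\{1,3\}$ and $p$ copies of $\{2,4\}$. For $\ell=2$, the basis dual to the $b_T$ consists of the non-crossing monomials in the Plücker coordinates. The expansion
$$(\Delta_{13}\Delta_{24})^p=\sum_{j}\binom pj(\Delta_{12}\Delta_{34})^j(\Delta_{14}\Delta_{23})^{p-j}$$
shows that the limiting law is binomial. Its parameter is the cross-ratio $\Delta_{12}\Delta_{34}/(\Delta_{13}\Delta_{24})$.

### 6.3. Boundary exponents and linear relations

Let $J\subset[m]$ be an interval. Let $\lambda_J(T)$ be the conjugate of $\mu_J(b_T)$, which has at most $N$ parts. By skew Howe duality it is the highest weight of a $\mathfrak{gl}_N$-constituent of $\bigotimes_{i\in J}\Lambda^{k_i}\mathbb C^N$. It records the representation through which the nodes in $J$ are attached to the others. Put $r_c=|I_c\cap J|$.

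**Corollary 6.4.** *Let $x_j=z+\varepsilon\eta_j$ for $j\in J$, with the other points fixed and different from $z$. Under $P_S$, the probability that $\lambda_J(T)=\lambda$ is either identically zero or asymptotic to*
$$C\,\varepsilon^{\frac12\sum_c(\lambda_c^2-r_c^2)}\qquad(\varepsilon\to0),$$
*for some $C>0$.*

*Proof.* By Proposition 5.1, each $T$ which contributes has $Z_T\sim C_T\,\varepsilon^{\sum_c\binom{\lambda_c}{2}}$ with $C_T>0$. The denominator of $P_S$ is asymptotic to a positive multiple of $\varepsilon^{\sum_c\binom{r_c}{2}}$. Finally $\sum_c\lambda_c=\sum_c r_c$. ∎

If all $r_c$ are equal, the exponent is $(\lambda,\lambda)/2$, computed in the weight lattice of $\mathfrak{sl}_N$. For $N=2$ this is the familiar exponent $j^2$ for $2j$ paths leaving a small boundary arc.

For $N=2$ the polynomials $Z_T$ of a given type are linearly independent. The last result shows how far this extends.

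**Proposition 6.5.** *If $k_i\in\{0,1,N-1,N\}$ for all $i$, then the $Z_T$ of type $k$ are linearly independent. This covers every type when $N\leq3$. For each $N\geq4$ there is a type for which they are dependent.*

*Proof.* Let $R$ be the space of forms of degree $N$ in the Plücker coordinates of $m$ vectors $w_i\in\mathbb C^\ell$. It is an irreducible $\mathfrak{gl}_m$-module under the polarization operators.

The $Z_T$ of type $k$ are obtained from a basis of the multidegree $k$ part of $R$ by substituting $w_i=(1,x_i,\dots,x_i^{\ell-1})$. Suppose that $f\in R$ has multidegree $k$ and vanishes after this substitution. I show that $f=0$, by induction on $m$.

*Some $k_i=0$.* Omit the site $i$.

*Some $k_i=N$.* Every Plücker factor then contains $i$, so $f$ is determined by a form in the vectors $w_j$ modulo $w_i$. Putting $x_i=0$ turns these vectors into $x_j(1,x_j,\dots,x_j^{\ell-2})$, and the induction hypothesis applies.

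*All $k_i=1$.* Then $f$ is multilinear, and the curve $(1,x,\dots,x^{\ell-1})$ spans $\mathbb C^\ell$. So $f=0$.

*All $k_i=N-1$.* Replace every subset by its complement. This is an isomorphism of Plücker rings. For increasing $x$ we have
$$\Delta_I(x)=\Delta_{[m]\setminus I}(x)\;\Delta_{[m]}(x)^{-1}\prod_{i\in I}\prod_{j\neq i}|x_i-x_j|,$$
so this case reduces to the previous one.

*The remaining case.* Here $N\geq3$, and $[m]$ is the disjoint union of two non-empty sets $U=\{j:k_j=N-1\}$ and $U'=\{i:k_i=1\}$. For $i\in U'$ and $j\in U$, the polarization of $f$ from $w_i$ to $w_j$ is $f|_{w_i=w_j}$. It vanishes by induction.

So $f$ is killed by the nilradical of the parabolic subalgebra defined by $U$. If $f\neq0$, its total degree in the vectors indexed by $U$ must be the largest that occurs in $R$, namely $N\min(\ell,|U|)$. But that degree is $(N-1)|U|$. This is less than $N|U|$, and it is less than $N\ell$ because $U'\neq\emptyset$. Hence $f=0$.

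Finally let $N\geq4$ and $\ell=3$, and denote Plücker coordinates by brackets. The form
$$\big([123][145][246][356]-[124][135][236][456]\big)\,[789]^{N-4}$$
is non-zero, by unique factorization. It vanishes after the substitution, because the two products in parentheses give the same twelve differences $x_j-x_i$. This is the classical condition for six points to lie on a conic. ∎

## References

[BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Parametrizations of canonical bases and totally positive matrices*, Adv. Math. 122 (1996).

[CKM] S. Cautis, J. Kamnitzer, S. Morrison, *Webs and quantum skew Howe duality*, Math. Ann. 360 (2014).

[CS] D. Chelkak, S. Smirnov, *Discrete complex analysis on isoradial graphs*, Adv. Math. 228 (2011).

[DKS] D. Douglas, R. Kenyon, H. Shi, *Dimers, webs, and local systems*, Trans. Amer. Math. Soc. 377 (2024).

[FLL] C. Fraser, T. Lam, I. Le, *From dimers to webs*, Trans. Amer. Math. Soc. 371 (2019).

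[FK] I. Frenkel, M. Khovanov, *Canonical bases in tensor products and graphical calculus for $U_q(\mathfrak{sl}_2)$*, Duke Math. J. 87 (1997).

[GP] M. Gasca, J. M. Peña, *Total positivity and Neville elimination*, Linear Algebra Appl. 165 (1992).

[Ka] M. Kashiwara, *Global crystal bases of quantum groups*, Duke Math. J. 69 (1993).

[Ke] R. Kenyon, *Conformal invariance of domino tiling*, Ann. Probab. 28 (2000).

[KS] R. Kenyon, H. Shi, *Planar 3-webs and the boundary measurement matrix*, arXiv preprint.

[KW] R. Kenyon, D. Wilson, *Boundary partitions in trees and dimers*, Trans. Amer. Math. Soc. 363 (2011).

[KK] M. Khovanov, G. Kuperberg, *Web bases for $\mathfrak{sl}(3)$ are not dual canonical*, Pacific J. Math. 188 (1999).

[LLR] A. Lafay, I. Le, J. Roussillon, *Degenerate conformal blocks for the $W_3$ algebra at $c=2$ and connection probabilities in the triple dimer model*, arXiv preprint.

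[La] T. Lam, *Dimers, webs, and positroids*, J. London Math. Soc. 92 (2015).

[Lu1] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.

[Lu2] G. Lusztig, *Total positivity in reductive groups*, in *Lie theory and geometry*, Birkhäuser, 1994.

[Ma] M. Mackaay, *The $\mathfrak{sl}_N$-web algebras and dual canonical bases*, J. Algebra 409 (2014).
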